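\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\title{K\"ahler Ricci Flow below Tian's Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the constant $\frac{n}{n+1}$ in Tian's criterion is not optimal for Fano manifolds of any dimension $n\ge2$. If $\alpha_G\ge \frac{n}{n+1}-\frac{n}{7(n+1)^3}$ for a compact group $G$, possibly trivial, then the K\"ahler Ricci flow converges exponentially fast to a K\"ahler Einstein metric. The condition $\alpha_G>\frac{n-1}{n}$ suffices if $G$ preserves no subvariety of degree at most two. We also construct Fano manifolds without K\"ahler Einstein metrics for which $\alpha_G\ge 1-\frac{6+o(1)}{n}$. So the best constant differs from $1$ by a quantity of exact order $\frac1n$.
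\end{abstract}

\section{Introduction}

Let $M$ be a Fano manifold of dimension $n\ge2$ and let $G$ be a compact subgroup of $\Aut(M)$. In \cite{Ti87}, Tian defined the invariant $\alpha_G(M)$ and proved that $M$ carries a K\"ahler Einstein (KE) metric when $\alpha_G(M)>\frac{n}{n+1}$. Under this hypothesis, Chen and Wang \cite{CW} showed directly that the K\"ahler Ricci flow from a $G$-invariant metric converges exponentially fast to a KE metric. Closely related results are due to Rubinstein \cite{Ru}. By the work of Perelman, Tian--Zhu \cite{TZ} and Collins--Sz\'ekelyhidi \cite{CSz}, the flow converges from every metric in the canonical class once a KE metric exists. What remains to be understood is the constant $\frac{n}{n+1}$.

Fujita \cite{Fu1} proved that equality may be allowed in Tian's condition (cf.\ \cite[\S1.4]{ACC} for the equivariant version). As far as we know, this is the strongest earlier result in general dimension. For singular Fano varieties even this step is impossible. Liu and Zhuang \cite{LZ2} found singular examples with $\alpha=\frac{n}{n+1}$ which are not K-polystable, and K-unstable ones with $\alpha=\frac{n-1}{n}$. Recently Liu and Wu \cite{LW} found K-unstable singular examples with $\alpha$ strictly between these two numbers.

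In this paper we go below $\frac{n}{n+1}$ for all Fano manifolds. Our main result (Theorem~\ref{thm:main}) is that a KE metric exists, and the flow converges exponentially fast, whenever
\[
 \alpha_G(M)\ \ge\ \frac{n}{n+1}-\frac{n}{7(n+1)^3}.
\]
If $G$ has no fixed point, then $\alpha_G(M)>\frac{2n-1}{2n+1}$ is enough. If $G$ preserves no proper subvariety of anticanonical degree at most two, then $\alpha_G(M)>\frac{n-1}{n}$ is enough (Theorem~\ref{thm:nofix}).

One may ask whether a constant independent of $n$, such as $\frac12$, would do for smooth $M$. The answer is no. For infinitely many $n$ we construct a Fano manifold without KE metric, and a finite group $G$, such that $\alpha_G\ge1-\frac{6}{n+2}$ (Theorem~\ref{thm:example}). We do not determine the best constant exactly.

Unlike the argument of \cite{CW}, ours is algebraic and relies on the solution of the Yau--Tian--Donaldson conjecture \cite{CDS,Ti15,DS}. We start from Fujita's observation \cite{Fu1} that, in the borderline case, the convex body attached to a destabilizing valuation is a pyramid. We need to know how far from a pyramid this body has to be. To see this we pass to the optimal degeneration $M_0$ of $M$. On $M_0$ the expected order of vanishing along every divisor is bounded above, while certain degrees and multiplicities are positive integers. These two facts force a definite defect. When the valuation is centered at a point, we also use that a smooth point has a coordinate function of small weight. This step is modeled on the Lichnerowicz obstruction of \cite{GMSY}.

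Section 2 fixes notation and lists the results we quote. Section 3 contains the estimates on $M_0$. In Section 4 we deduce the convergence theorems and construct the examples.

\section{Basic K-stability}

Fix a $G$-invariant K\"ahler form $\omega\in2\pi c_1(M)$. Then $\alpha_G(M)$ is the supremum of those $a>0$ for which $\int_Me^{-a(\varphi-\sup\varphi)}\omega^n$ is bounded over all $G$-invariant K\"ahler potentials $\varphi$. By the K\"ahler Ricci flow we mean $\partial_t\omega_t=\omega_t-\mathrm{Ric}(\omega_t)$ with $\omega_0\in2\pi c_1(M)$.

\begin{proposition}[\cite{TZ,CSz}]\label{prop:flow}
If $M$ admits a KE metric, then for every initial metric the K\"ahler Ricci flow converges exponentially fast to a KE metric.
\end{proposition}

Let $X$ be a Fano variety with klt singularities. We write $L=-K_X$, and $m$ always denotes a sufficiently divisible positive integer. An \emph{order function} $\psi$ assigns to each nonzero $s\in H^0(X,mL)$ a number $\psi(s)\in[0,Cm]$, depending only on $\Div s$, such that
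\[
 \psi(ss')=\psi(s)+\psi(s'),\qquad \psi(s+s')\ge\min\{\psi(s),\psi(s')\}.
\]
For $\Theta=\frac1m\Div s$ we put $\psi(\Theta)=\psi(s)/m$. Define
\[
 T(\psi)=\sup_\Theta\psi(\Theta),\qquad
 S(\psi)=\lim_{m\to\infty}\ \max_{\{s_i\}}\ \frac{\sum_i\psi(s_i)}{m\,h^0(X,mL)},
\]
where $\{s_i\}$ runs over the bases of $H^0(X,mL)$. A divisorial valuation $w$ gives an order function, and we denote its log discrepancy by $A(w)$. The stability threshold \cite{FO,BJ} is $\delta(X)=\inf_wA(w)/S(w)$. The variety $X$ is K-semistable exactly when $\delta(X)\ge1$ \cite{Fu2,Li}, and this holds if $X$ admits a KE metric \cite{Be}.

If $v$ is a $G$-invariant divisorial valuation on $M$, then
\begin{equation}\label{eq:alpha}
 \alpha_G(M)\le A(v)/T(v).
\end{equation}
Indeed, let $t<T(v)$ and let $\{s_i\}$ be an orthonormal basis of the space of sections of $mL$ with $v(s)\ge mt$. Then $\varphi=\frac1m\log\sum|s_i|^2$ is a decreasing limit of $G$-invariant K\"ahler potentials, and $e^{-a\varphi}$ is not integrable for $at\ge A(v)$.

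\begin{proposition}[Optimal degeneration]\label{prop:deg}
Suppose $M$ admits no KE metric. Then $\delta=\delta(M)\le1$, and there is a $G$-invariant divisorial valuation $v$ with $A(v)=\delta S(v)$ which has the following property. Put
\[
 R_{m,j}=\frac{\{s\in H^0(M,mL):v(s)\ge j\}}{\{s\in H^0(M,mL):v(s)>j\}},\qquad R_m=\bigoplus_jR_{m,j}.
\]
Then $M_0=\mathrm{Proj}\bigoplus_mR_m$ is the central fiber of a special test configuration of $M$. In particular, $M_0$ is a klt Fano variety with a nontrivial $\C^*$-action, and $R_m=H^0(M_0,mL)$. Moreover, $\delta(M_0)=\delta$.
\end{proposition}

For $\delta<1$, the test configuration exists by \cite[Theorem 1.2]{LXZ} and \cite[Theorem 1.1]{BLZ}. There is a canonical choice of it by \cite[Theorem 1.2]{BHLX}, so $v$ can be taken invariant. If $M$ is K-semistable, then \cite{DS} provides a nontrivial $G$-equivariant special test configuration with zero Futaki invariant. Its valuation satisfies $A(v)=S(v)$ by \cite{Fu2,Li}, and its central fiber is K-semistable by \cite[Lemma 3.1]{LWX}.

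We use Okounkov bodies as in \cite{LM,KK}. A $\mathbb{Z}^n$-valued valuation of linear growth, which takes $h^0(X,mL)$ values on $H^0(X,mL)$, defines a convex body in $\R^n$. The values divided by $m$ become equidistributed in this body. A flag which begins with a given divisor leads to the next statement.

\begin{proposition}[\cite{LM,BC}, cf.\ \cite{BJ}]\label{prop:ok}
Let $F$ be a prime divisor on $X$. There are a convex body $\Delta\subset\R^n$ and a point $\nu(\Theta)\in\Delta$ for each effective $\Theta\sim_\Q L$, with the following properties.
\begin{enumerate}
\item The first coordinate of $\nu(\Theta)$ is $\ord_F\Theta$. The mean of the first coordinate over $\Delta$ is $S(\ord_F)$.
\item For each order function $\psi$ there is a bounded concave function $\tilde\psi\ge0$ on $\Delta$, with mean $S(\psi)$, such that $\tilde\psi(\nu(\Theta))\ge\psi(\Theta)$ for all $\Theta$.
\end{enumerate}
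\end{proposition}

\begin{proposition}[\cite{LZ1}]\label{prop:sesh}
If the Seshadri constant of $-K_X$ at some smooth point exceeds $n=\dim X$, then $X\cong\CP^n$.
\end{proposition}

\section{Estimates on the Optimal Degeneration}

We begin with two lemmas on convex bodies. For a function $\phi$ with mean $\bar\phi$ on a convex body in $\R^n$, define its \emph{defect} by
\[
 D(\phi)=(n+1)\bar\phi-1.
\]
It vanishes if the body is a pyramid and $\phi$ is the affine function equal to $1$ at the apex and to $0$ on the base.

\begin{lemma}\label{lem:seg}
Let $\Delta\subset\R^n$ be a convex body and $o,q\in\Delta$. Let $u\ge0$ be affine and let $\phi\ge0$ be bounded and concave on $\Delta$, with $u(o)=1\le\phi(o)$. Then $D(u)\ge0$, $D(\phi)\ge0$, and
\begin{equation}\label{eq:close}
 \phi(q)-u(q)\le(e-1)D(\phi)+D(u).
\end{equation}
If moreover $u(q)=0$ and $\phi(q)\ge1-\kappa$ for some $\kappa\in(0,1)$, then
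\begin{equation}\label{eq:seg}
 2\kappa(1-\kappa)\le(e^2-1)D(\phi)+\kappa^2D(u).
\end{equation}
\end{lemma}

\begin{proof}
Place $\Delta$ at height $h=1$ in $\R^{n+1}$, and let $C$ be the cone over it. Extend $u$ and $\phi$ to $C$ homogeneously of degree one. Then $u$ is linear and $\phi$ is superadditive. Let $\E$ be the expectation for the probability measure on $C$ with density proportional to $e^{-h}$. We have $\E\phi=1+D(\phi)$ and $\E u=1+D(u)$.

For $x\in\Delta$ and $r>0$ we have $C+rx\subset C$. So every function $\Psi\ge0$ satisfies
\begin{equation}\label{eq:shift}
 \E\,\Psi(\cdot+rx)\le e^r\,\E\Psi .
\end{equation}
If $\Psi$ is nondecreasing in the direction $x$, with lower right derivative $\partial_x\Psi$, then Fatou's lemma gives
\begin{equation}\label{eq:der}
 \E\,\partial_x\Psi\le\E\Psi .
\end{equation}

Taking $x=o$ and $\Psi=\min\{\phi,u\}$ in (\ref{eq:der}), we get $\E\min\{\phi,u\}\ge1$. Hence both defects are nonnegative, and $\E(\phi-u)_+\le D(\phi)$. By superadditivity and (\ref{eq:shift}),
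\[
 D(\phi)-D(u)+\phi(q)-u(q)\le\E\,(\phi-u)_+(\cdot+q)\le eD(\phi).
\]
This is (\ref{eq:close}).

To prove (\ref{eq:seg}), put $\gamma=\frac{\kappa}{1-\kappa}$ and define two functions of $u$:
\[
 z=(2-\gamma u)_+,\qquad \chi=(1+\gamma)(e^z-1)-z .
\]
The function $\chi$ is nonnegative and nonincreasing. Its value $\chi_0$ at $u=0$ is at most $\frac{e^2-1}{1-\kappa}$. Let $\chi'$ be its right derivative. Apply (\ref{eq:der}) to $\phi\,(\chi_0-\chi)$ in the direction $o$, and to $\phi\,(\chi-\chi')$ in the direction $q$, along which $u$ is constant. We obtain
\begin{align*}
 \E[\chi_0-\chi-\phi\chi']&\le\E[\phi(\chi_0-\chi)],\\
 (1-\kappa)\,\E[\chi-\chi']&\le\E[\phi(\chi-\chi')].
\end{align*}
The sum of these inequalities is
\[
 \chi_0D(\phi)\ge\E[-\kappa\chi-(1-\kappa)\chi']=\kappa\,\E[z+\gamma\mathbf 1_{z>0}].
\]
Finally, apply (\ref{eq:der}) to $(\gamma u-2)_+=z+\gamma u-2$ in the direction $o$. This gives $\E[z+\gamma\mathbf 1_{z>0}]\ge2-\gamma D(u)$. Therefore $\frac{e^2-1}{1-\kappa}D(\phi)\ge\kappa(2-\gamma D(u))$, which is (\ref{eq:seg}).
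\end{proof}

\begin{lemma}\label{lem:ray}
Let $1\le k\le n-1$ and let $\Delta'\subset\R^{n-k}$ be a convex body containing $0$. Let $\ell\ge0$ be a nonzero concave function on $\Delta'$. Write $\av{\cdot}$ for the mean over $\Delta'$ with weight $\ell^k$. Then
\begin{equation}\label{eq:max}
 \sup\ell\le\frac{n+1}{k+1}\av{\ell}.
\end{equation}
Suppose that $k\ell(0)\ge d\av{\ell}$ for some $d\in(0,1]$. Then every linear function $t$ with $t\le T$ on $\Delta'$ satisfies $\av{t}\le\frac{n-d}{n+1-d}\,T$.
\end{lemma}

\begin{proof}
Parametrize each maximal segment of $\Delta'$ issuing from $0$ by $\rho\in[0,1]$. The measure induced on it is proportional to $\ell^k\rho^{n-k-1}d\rho$. Put $\tau=\ell-\rho\,\partial_\rho\ell$. Concavity gives $\tau\ge\ell(0)$.

The integral of $\partial_\rho(\rho^{n-k}\ell^{k+1})$ is nonnegative. This says that $(n+1)\av{\ell}\ge(k+1)\av{\tau}\ge(k+1)\ell(0)$. Any point of $\Delta'$ can play the role of $0$ here, so (\ref{eq:max}) follows.

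Put $\theta=1-\rho$. The integral of $\partial_\rho(\theta\rho^{n-k}\ell^{i})$ vanishes. For $i=k$ and $i=k+1$ this gives
\[
 (n+1)\av{\theta}-1=k\av{\theta\tau/\ell},\qquad
 \av{\ell}=(n+2)\av{\theta\ell}-(k+1)\av{\theta\tau}.
\]
Normalize $\av{\ell}=1$, so that $\tau\ge d/k$, and put $c=\frac{d}{n+2}$. By (\ref{eq:max}) we have $k/\ell\ge c(k+1)$. Adding $c$ times the second identity to the first, we find
\begin{align*}
 (n+1)\av{\theta}-1+c
 &=\Big\langle\theta\Big(\tau\big(\tfrac k\ell-c(k+1)\big)+d\ell\Big)\Big\rangle\\
 &\ge\Big\langle\theta\Big(\tfrac d\ell-2cd+d\ell\Big)\Big\rangle
 \ \ge\ 2d(1-c)\av{\theta}.
\end{align*}
It follows that
\[
 \frac1{\av{\theta}}\le\frac{n+1}{1-c}-2d=n+1+\frac{(n+1)d}{n+2-d}-2d\le n+1-d .
\]
Since $t\le T\rho=T(1-\theta)$, the lemma is proved.
\end{proof}

For the rest of this section, $M$ admits no KE metric, and $v,\delta,M_0$ are as in Proposition~\ref{prop:deg}. We write $A,S,T$ for $A(v),S(v),T(v)$. Let $Z\subsetneq M$ be the center of $v$. It is irreducible and $G$-invariant. The \emph{degree} of a $k$-dimensional subvariety $Z\subset M$ is $\deg Z=(-K_M)^k\cdot Z$.

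\begin{lemma}\label{lem:fib}
Suppose a subspace $W\subset R_m$ maps $M_0$ rationally onto a projective variety of dimension $k$ and of projective degree $(m\ell_0)^k$, where $1\le k\le n-1$.
\begin{enumerate}
\item We have $\delta\ell_0\le n+1$.
\item If $W\subset R_{m,0}$ and $0<d\le\min\{1,\frac{k}{k+1}\delta\ell_0\}$, then $S\le\frac{n-d}{n+1-d}\,T$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a general point of $M_0$ choose algebraic local coordinates $y_1,\dots,y_n$, the first $k$ of which are pulled back from the image. Trivialize $mL$ by an element of $W$. Order the monomials $y^\beta$ first by $\beta_1+\dots+\beta_k$ and then lexicographically. The lowest exponent of a section defines an Okounkov body $\Delta\subset\R_{\ge0}^n$.

Let $w$ be the order of vanishing along $\{y_1=\dots=y_k=0\}$. Then $A(w)=k$. The mean of $\beta_1+\dots+\beta_k$ over $\Delta$ is $S(w)$, which is at most $k/\delta$ because $\delta(M_0)=\delta$.

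Let $\Delta'$ be the projection of $\Delta$ to the last $n-k$ coordinates, and write the volume of the fibers as $\ell^k/k!$. The function $\ell$ is concave by the Brunn--Minkowski inequality. On a subset of $\R^k_{\ge0}$ of volume $\ell^k/k!$, the mean of $\beta_1+\dots+\beta_k$ is at least $\frac{k}{k+1}\ell$, its value on the standard simplex of side $\ell$. Hence
\[
 \av{\ell}\le(k+1)/\delta .
\]
The polynomials of degree $i$ in $W$ are functions of $y_1,\dots,y_k$. They give $(1+o(1))(im\ell_0)^k/k!$ lattice points of $im\Delta\cap(\R^k\times0)$. So $\ell(0)\ge\ell_0$, and part 1 follows from (\ref{eq:max}).

In part 2 the map is constant on $\C^*$-orbits. We may therefore assume that $\Sigma=\{y_n=0\}$ is transversal to the orbit through our point. Restriction to $\Sigma$ is injective on each $R_{m,j}$ and preserves the order along $\{y_1=\dots=y_k=0\}$. To a section whose lowest homogeneous component is $s_j\in R_{m,j}$ we now attach $(\beta_1,\dots,\beta_{n-1},j)$, where $\beta$ is the lowest exponent of $s_j|_\Sigma$. Everything above remains valid for the resulting Okounkov body. Its last coordinate $t$ is a linear function on $\Delta'$ with $t\le T$ and $\av{t}=S$. As $k\ell(0)\ge d\av{\ell}$, Lemma~\ref{lem:ray} applies.
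\end{proof}

\begin{theorem}\label{thm:pos}
Suppose $k=\dim Z\ge1$, and let $d=\min\{1,\frac{k}{k+1}(\deg Z)^{1/k}\}$. Then
\[
 \frac AT\le\frac{n-d}{n+1-d}\le\frac{2n-1}{2n+1}.
\]
\end{theorem}

\begin{proof}
In large degrees, $\bigoplus_mR_{m,0}$ is the section ring of $(Z,L|_Z)$. So Lemma~\ref{lem:fib} applies to $W=R_{m,0}$, with $\ell_0=(\deg Z)^{1/k}$ and with $\delta d$ in place of $d$. It gives
\[
 \frac AT=\frac{\delta S}{T}\le\delta-\frac{\delta}{n+1-\delta d}.
\]
For $\delta\le1$ the derivative of the right side in $\delta$ is at least $1-\frac{n+1}{n^2}>0$. This proves the first inequality. The second holds because $\deg Z\ge1$, so that $d\ge\frac12$.
\end{proof}

\begin{theorem}\label{thm:point}
If $Z$ is a point, then $\displaystyle \frac AT<\frac{n}{n+1}-\frac{n}{7(n+1)^3}$.
\end{theorem}

\begin{proof}
Put $\eps=\frac1{7(n+1)^2}\le\frac1{63}$ and suppose that $A/T\ge\frac{n}{n+1}(1-\eps)$. We shall show that $M\cong\CP^n$, which is absurd since $M$ has no KE metric. For an order function $\psi$ on $M_0$ we write $D(\psi)=(n+1)S(\psi)-1$.

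\medskip
\noindent\textit{Step 1. An integral divisor on $M_0$.}

The space $R_{m,0}$ is spanned by the class $\bar s_0$ of any $s_0\in H^0(M,mL)$ which does not vanish at $Z$. So $\Theta=\frac1m\Div\bar s_0$ is independent of $m$. For large $N$, choose members of $|NL|$ and $|(N+1)L|$ on $M$ which miss $Z$. Their limits in the test configuration are integral Weil divisors on $M_0$. Passing to multiples, we see that these limits are $N\Theta$ and $(N+1)\Theta$. Hence $\Theta$ has integer coefficients.

For $s\in R_m$ put $\phi(s)=m-j/T$, where $j$ is the highest weight occurring in $s$. This is an order function with $\phi(\Theta)=1$ and $S(\phi)=1-S/T$. Thus
\[
 \frac AT=\frac{\delta\,(n-D(\phi))}{n+1}.
\]
If $F$ is a component of $\Theta$ with coefficient $b$, put $u_F=\ord_F/b$. Through Proposition~\ref{prop:ok}, Lemma~\ref{lem:seg} applies to $u_F$ and any order function $\psi$ with $\psi(\Theta)=1$, where $o=\nu(\Theta)$. In particular $D(\phi)\ge0$, so our assumption implies $\delta\ge1-\eps$. With $\eta=\delta^{-1}-1\ge0$ we get
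\begin{equation}\label{eq:small}
 D(\phi)\le n\eps,\qquad \eta\le\tfrac{63}{62}\eps,\qquad
 0\le D(u_F)\le\frac{(n+1)(1+\eta)}{b}-1 .
\end{equation}
The last inequality is $S(\ord_F)\le1/\delta(M_0)$. Since $(n+1)\eta<1$, it shows that $b\in\{1,\dots,n+1\}$.

\medskip
\noindent\textit{Step 2. The coordinate functions.}

Choose $s_1,\dots,s_n\in H^0(M,mL)$ such that the $s_j/s_0$ are local coordinates centered at $Z$. After a linear change, their initial forms $\bar s_j\in R_m$ are linearly independent, and the numbers $a_j=(n+1)v(s_j)/T$ satisfy $0<a_1\le\dots\le a_n$. The union of the coordinate hyperplanes is log canonical, so $\sum v(s_j)\le A$. As $A/T\le\frac n{n+1}$, we have
\begin{equation}\label{eq:sum}
 a_1+\dots+a_n\le n .
\end{equation}

The rational function $f_j=\bar s_j/\bar s_0$ on $M_0$ is not constant, and its poles lie on $\Theta$. Let $\lambda_j$ be the largest number such that
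\[
 \Theta_j=\Theta+\lambda_j\Div f_j
\]
is effective. Some component $F_j$ of $\Theta$ does not occur in $\Theta_j$. Then $\lambda_j=b_j/p_j$, where $b_j$ is the coefficient of $F_j$ in $\Theta$ and $p_j\ge1$ is the order of the pole of $f_j$ along $F_j$. Note that $\phi(\Theta_j)=1-\frac{\lambda_ja_j}{n+1}$.

We claim that every order function $\psi$ with $\psi(\Theta)=1$ and $D(\psi)\le n\eps$ satisfies
\begin{equation}\label{eq:claim}
 (n+1)\big(1-\psi(\Theta_j)\big)>\min\{b_j,n\}.
\end{equation}
If not, (\ref{eq:seg}) applies with $u=u_{F_j}$, $q=\nu(\Theta_j)$ and $\kappa=\frac{\min\{b_j,n\}}{n+1}$. By (\ref{eq:small}) we have $\kappa^2D(u)\le\kappa(1-\kappa)+\eta$. Hence
\[
 7n\eps=\frac{n}{(n+1)^2}\le\kappa(1-\kappa)\le(e^2-1)n\eps+\tfrac{63}{62}\eps .
\]
This is impossible because $(8-e^2)n>1.2$. The claim is proved.

\medskip
\noindent\textit{Step 3. We have $\lambda_j=n+1$ for all $j$.}

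For $\psi=\phi$, inequality (\ref{eq:claim}) reads
\begin{equation}\label{eq:bp}
 \frac{b_ja_j}{p_j}>\min\{b_j,n\}\ge\frac{n}{n+1}\,b_j .
\end{equation}
Since $a_1\le1$, this forces $b_1=n+1$ and $p_1=1$. Put $u=u_{F_1}$. Then $D(u)\le\eta$ by (\ref{eq:small}).

Let $p_j'=-\ord_{F_1}f_j\in\mathbb Z$, so that $u(\Theta_j)=1-\frac{\lambda_jp_j'}{n+1}$. Inequality (\ref{eq:close}) at $q=\nu(\Theta_j)$ gives
\begin{equation}\label{eq:27}
 \lambda_j(p_j'-a_j)\le(n+1)\big((e-1)n\eps+\eta\big)\le2(n+1)^2\eps=\tfrac27 .
\end{equation}
For $j=1$ this says that $a_1\ge1-\frac{2}{7(n+1)}$. By (\ref{eq:sum}), it follows that $a_j\le n-(n-1)a_1<\frac97$ for every $j$. Now (\ref{eq:bp}) gives $p_j<\frac32\cdot\frac97<2$. So $p_j=1$ and $\lambda_j=b_j\ge1$. Then (\ref{eq:27}) gives $p'_j<\frac{11}{7}$, that is, $p_j'\le1$.

Since $D(u)\le\eta\le n\eps$, we may take $\psi=u$ in (\ref{eq:claim}). We find $b_j\ge b_jp_j'>\min\{b_j,n\}$. Therefore $\lambda_j=b_j=n+1$.

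\medskip
\noindent\textit{Step 4. We have $M_0\cong\CP^n$.}

By Step 3, $\bar s_0P(f_1,\dots,f_n)$ lies in $R_m$ for every polynomial $P$ of degree at most $m(n+1)$. Let $W$ be the space of these sections. Let $V\subset\CP^n$ be the closure of the image of $(1:f_1:\dots:f_n)$, and let $k=\dim V\ge1$. The variety $V$ lies in no hyperplane, since the $\bar s_j$, $0\le j\le n$, are linearly independent. If $k<n$, its projective degree is therefore at least $2$. Then Lemma~\ref{lem:fib} applies to $W$ with $\ell_0\ge2^{1/k}(n+1)$. It gives $1+\eta\ge2^{1/k}>1+\frac1{2n}$, contrary to (\ref{eq:small}).

So $k=n$, and the $f_j$ are local coordinates at a general point of $M_0$. At such a point $mL$ separates $m(n+1)$-jets, and the Seshadri constant of $L$ is at least $n+1$. By Proposition~\ref{prop:sesh}, $M_0\cong\CP^n$. Since $\CP^n$ is locally rigid, $M\cong\CP^n$.
\end{proof}

\section{Application of the Estimates}

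The convergence theorems now follow quickly. Recall that $n\ge2$ and that $G\subset\Aut(M)$ is compact.

\begin{theorem}\label{thm:main}
Suppose $M^n$ is a Fano manifold and
\[
 \alpha_G(M)\ge\frac{n}{n+1}-\frac{n}{7(n+1)^3}.
\]
Then $M$ admits a KE metric. The K\"ahler Ricci flow from any metric in $2\pi c_1(M)$ converges exponentially fast to a KE metric.
\end{theorem}

\begin{proof}
Suppose there is no KE metric. The number $\frac{2n-1}{2n+1}=\frac n{n+1}-\frac1{(n+1)(2n+1)}$ is smaller than the stated bound. So Theorems~\ref{thm:pos} and~\ref{thm:point} give $A/T<\alpha_G(M)$, contrary to (\ref{eq:alpha}). Convergence follows from Proposition~\ref{prop:flow}.
\end{proof}

\begin{remark}
Smoothness cannot be dropped. The examples of \cite{LZ2} with $\alpha=\frac n{n+1}$ and no KE metric are Gorenstein and have a single singular point. What fails for them is inequality (\ref{eq:sum}).
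\end{remark}

\begin{theorem}\label{thm:nofix}
The conclusion of Theorem~\ref{thm:main} also holds in each of the following cases.
\begin{enumerate}
\item $G$ has no fixed point and $\alpha_G(M)>\frac{2n-1}{2n+1}$.
\item $G$ has no fixed point, $\alpha_G(M)>\frac{n-1}{n}$, and every $G$-invariant irreducible subvariety of dimension $k\in[1,n-1]$ has degree at least $(1+\frac1k)^k$.
\end{enumerate}
The condition on degrees holds if they are all at least $3$. It is automatic if the Fano index of $M$ is at least $2$.
\end{theorem}

\begin{proof}
If there is no KE metric, the center $Z$ has positive dimension. Then Theorem~\ref{thm:pos} contradicts (\ref{eq:alpha}), where $d=1$ in the second case. The last two assertions follow from $(1+\frac1k)^k\le\min\{3,2^k\}$.
\end{proof}

We turn to examples, which show that the constant must tend to $1$. For finite $G$, Demailly's theorem \cite[Theorem A.3]{CSh} says that $\alpha_G(M)$ is the supremum of those $\lambda$ for which $(M,\lambda\Gamma)$ is klt for all $G$-invariant effective $\Gamma\sim_\Q-K_M$. We estimate it by Nadel's method \cite{Na}. The examples are fibrations, and we first treat their fibers.

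\begin{lemma}\label{lem:fiber}
Let $r\ge6$, and let $X$ be the blowup of $\CP^r$ along a smooth complete intersection of two hypersurfaces of degree $r$. Then $(X,\lambda\Gamma)$ is klt for every effective $\Gamma\sim_\Q-K_X$ and every $0<\lambda<\frac{r-2}{r+1}$.
\end{lemma}

\begin{proof}
We recall an estimate of Cheltsov and Pukhlikov \cite{Ch,Pu}. Let $V\subset\CP^N$ be a smooth hypersurface of degree $r$, with $N\in\{r-1,r\}$, and let $\Gamma_V\sim_\Q\cO_V(1)$ be effective. Then
\begin{equation}\label{eq:hyp}
 (V,\mu\Gamma_V)\ \text{is klt for}\ 0<\mu<\tfrac{N-1}{r}.
\end{equation}
Indeed, $\Gamma_V$ has multiplicity at most one along every curve \cite{Pu}, so the non-klt points are isolated. A general projection sends such a point to an isolated non-klt point of a divisor of degree $\mu r<N-1$ on $\CP^{N-1}$. After adding a general hyperplane, this contradicts the connectedness of the non-klt locus.

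Fix $0<\mu<\frac{r-2}{r}$. The pencil defines a morphism $X\to\CP^1$. Each fiber $V$ is a hypersurface of degree $r$ in $\CP^r$. It is smooth along the base locus, so it has finitely many singular points. Write $\Gamma=cV+\Gamma'$ with $V\not\subset\mathrm{Supp}\,\Gamma'$. Then $c\le\frac{r+1}{r}$, so $\mu c<1$. Also $\Gamma'|_V\sim_\Q\cO_V(1)$.

By (\ref{eq:hyp}) and inversion of adjunction, the non-klt locus of $(X,\mu\Gamma)$ misses every smooth fiber. It also misses a general hyperplane section of every singular fiber. Hence it is finite. The multiplier ideal $\cJ$ of $\mu\Gamma$ has $H^1(X,\cJ)=0$ by Nadel vanishing, so it contains the maximal ideal $\mathfrak m$ of a point. For every divisorial valuation $w$ we get
\[
 \mu\,w(\Gamma)<A(w)+w(\mathfrak m)\le\tfrac{r+1}{r}A(w).
\]
So $(X,\frac{r}{r+1}\mu\Gamma)$ is klt.
\end{proof}

\begin{theorem}\label{thm:example}
Let $p\ge7$ be a prime and $n=2p-2$. There are a Fano manifold $M^n$ with $\delta(M)<1$ and a finite group $G\subset\Aut(M)$ such that
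\[
 \alpha_G(M)\ge1-\frac6{n+2}.
\]
In particular, no K\"ahler Ricci flow on $M$ converges to a KE metric on $M$.
\end{theorem}

\begin{proof}
Put $r=p-1$ and $\zeta=e^{2\pi\sqrt{-1}/p}$. We use variables $x=(x_1,\dots,x_r)$ and $y=(y_0,\dots,y_r)$, with indices read modulo $p$. Let $\sigma$ act by $x_i\mapsto\zeta^ix_i$ and $y_j\mapsto y_{j+1}$. Let $B=\CP^r$ have coordinates $y$. Put $\hat y_k=\sum_j\zeta^{kj}y_j^r$ and $B_k=\{\hat y_k=0\}\subset B$.

\medskip
\noindent\textit{Step 1. The equations.}

Let $\tilde g$ be a general form of degree $r$ in $x$. The polynomials
\[
 g=\sum_{i=1}^rx_i^{r-1}x_{2i},\qquad f=\sum_{j=0}^ry_j^r\,\tilde g(\sigma^jx)
\]
are $\sigma$-invariant. The hypersurface $V_g=\{g=0\}\subset\CP^{r-1}$ is smooth. To see this, note that at a critical point the monomials $m_i=x_i^{r-1}x_{2i}$ satisfy $(r-1)m_{2i}+m_i=0$, so they all vanish. If $x_i\ne0$, then $x_{2i}=0$ and $\partial g/\partial x_{2i}=x_i^{r-1}\neq0$. We need two more facts.

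(a) \emph{The divisor $\{f=0\}$ on $V_g\times B$ is smooth.} The fixed points of $\sigma$ in $\CP^{r-1}$ are the coordinate points, where $\tilde g\neq0$. Every other orbit consists of $p$ points, and these impose independent conditions on forms of degree $p-1$. By generic smoothness, the $p$ divisors $\{\tilde g(\sigma^jx)=0\}$ are smooth and cross normally on $V_g$. At a singular point of $\{f=0\}$ we would have $y_j\,\tilde g(\sigma^jx)=0$ for all $j$, and $\sum_jy_j^r\,d\tilde g(\sigma^jx)=0$ on $V_g$. This forces $y=0$.

(b) \emph{For each $k$ and general $y\in B_k$, the divisor $\{f(\cdot,y)=0\}$ on $V_g$ is smooth.} Write $\tilde g=\sum_l\tilde g_l$, where $\tilde g_l$ has weight $l$ under $\sigma$. Then $f=\sum_l\hat y_l\tilde g_l$. Fix $y\in B_k$ lying on no other $B_l$. Then $f(\cdot,y)$ is a general combination of the monomials of weight different from $k$. These include $x_i^r$ for $i\ne-k$. So the system has no base point if $k=0$, and otherwise its only base point is the coordinate point of $x_{-k}$. In that case it contains $x_{-k}^{r-1}x_i$ for all $i\ne-k$, so its general member cuts $V_g$ smoothly at the base point. Now (b) follows from Bertini's theorem.

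\medskip
\noindent\textit{Step 2. The manifold.}

Let $Y$ be the toric $\CP^r$-bundle over $B$ with fiber coordinates $x_0,x_1,\dots,x_r$, graded by
\[
 \deg x_0=\xi,\qquad\deg x_i=\xi-H\ \ (i\ge1),\qquad\deg y_j=H .
\]
Its nef cone is spanned by $\xi$ and $H$, and $-K_Y=(r+1)\xi+H$. Put $h=x_0^r+f$ and $Q=\{g=h=0\}\subset Y$. Then $Q$ misses the section $Z=\{x_1=\dots=x_r=0\}$. It is a cyclic cover of $V_g\times B$ branched along $\{f=0\}$, so it is smooth by (a).

Let $M$ be the blowup of $Y$ along $Q$, with exceptional divisor $E$ and projection $\pi:M\to B$. The ideal of $Q$ is generated by the sections $h$ and $gy_j^r$ of $r\xi$. So $r\xi-E$ is base point free, and it is ample over $Y$. Hence
\[
 -K_M=(\xi+H)+(r\xi-E)
\]
is ample. Let $G$ be generated by $\sigma$, which fixes $x_0$, and by the maps multiplying the $y_j$ by $r$-th roots of unity. It preserves $g$ and $h$, so it acts on $M$.

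\medskip
\noindent\textit{Step 3. We have $\delta(M)<1$.}

Let $v$ be the order of vanishing along $Z$, so that $A(v)=r$. The sections of $-mK_M$ are the elements of $(g,h)^m$ of degree $m(r+1)\xi+mH$. The initial forms $g$ and $x_0^r$ are a regular sequence, so the initial ideal is $(g,x_0^r)^m$. Its part of weight $j$, where $0\le j\le m(r+1)$, consists of the products
\[
 x_0^{m(r+1)-j}\,g^c\,P(x,y),\qquad c=\max\{0,\lceil(j-m)/r\rceil\},
\]
with $P$ of bidegree $(j-rc,\,m+j)$. So $S(v)$ is the mean of $t$ for the density $\min\{t,1\}^{r-1}(1+t)^r$ on $[0,r+1]$.

The density $(1+t)^r$ on $[-1,r+1]$ has mean exactly $r$. Ours is obtained from it by removing mass where $t<1$. Hence $S(v)>r=A(v)$.

\medskip
\noindent\textit{Step 4. We have $\alpha_G(M)\ge\frac{r-2}{r+1}=1-\frac{6}{n+2}$.}

Let $\Gamma\sim_\Q-K_M$ be effective and $G$-invariant, and let $0<\lambda<\frac{r-2}{r+1}$. Suppose the multiplier ideal $\cJ$ of $\lambda\Gamma$ is nontrivial. Then $I=\pi_*\cJ$ defines a nonempty $G$-invariant subscheme $V\subset B$, supported on the image of the non-klt locus. The relative and absolute Nadel vanishing theorems give $H^i(B,I(j))=0$ for $i>0$ and $j\ge0$. Consequently $H^0(\cO_V)=\C$ and $H^i(\cO_V)=0$ for $i>0$. Moreover $I(r)$ is globally generated, by Castelnuovo--Mumford regularity.

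Since $\chi(\cO_V)=1$ is not divisible by $p$, the map $\sigma$ has a fixed point on $V$. All coordinates of this point are nonzero, so $H^0(I(r))$ contains no monomial. Under the diagonal subgroup of $G$, a monomial of degree $r$ is determined by its character unless it is one of the $y_j^r$. Hence $H^0(I(r))$ lies in the span of the $y_j^r$. So $V$ is a complete intersection of $c$ hypersurfaces of degree $r$, for some $c\ge0$. If $c\ge2$, then $cr\ge r+1$ and $H^{r-c+1}(B,I)\ne0$, which is excluded. Therefore $c\le1$, and by $\sigma$-invariance $V$ contains some $B_k$.

Write $\Gamma=a\,\pi^*B_k+\Gamma'$, where $\Gamma'$ does not contain the prime divisor $\pi^*B_k$. Sections of $-mK_M$ have degree at most $m(r+2)$ in $y$. So $a\le\frac{r+2}{r}$ and $\lambda a<1$. For general $y\in B_k$, fact (b) shows that $X=\pi^{-1}(y)$ is a manifold as in Lemma~\ref{lem:fiber}. Hence $(X,\lambda\Gamma'|_X)$ is klt. By inversion of adjunction, $(M,\pi^*B_k+\lambda\Gamma')$ is plt near $X$. So $(M,\lambda\Gamma)$ is klt near $X$, which contradicts $y\in V$.
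\end{proof}

\begin{corollary}\label{cor:best}
Let $\alpha_n^*$ be the supremum of $\alpha_G(M)$ over all Fano manifolds $M^n$ without KE metric and all compact $G\subset\Aut(M)$. For $n\ge12$,
\[
 1-\frac{12}{n+2}\le\alpha_n^*\le\frac{n}{n+1}-\frac{n}{7(n+1)^3}.
\]
Moreover, $\alpha_n^*\ge1-\frac{6+o(1)}{n}$ as $n\to\infty$.
\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{thm:main}. Let $p$ be the largest prime with $j=n-(2p-2)\ge0$, and take $(M,G)$ from Theorem~\ref{thm:example}. The product $M\times\CP^j$ is destabilized by $Z\times\CP^j$. Its $G\times PU(j+1)$-invariant potentials come from $M$. Hence $\alpha^*_n\ge1-\frac3p$. The lower bounds follow from Bertrand's postulate and the prime number theorem.
\end{proof}

\begin{remark}
We do not know the limit of $n(1-\alpha_n^*)$, nor whether $\alpha_n^*\le\frac{n-1}{n}$ for all $n$. By Theorem~\ref{thm:pos}, in a counterexample to the latter inequality the center of $v$ would be a point, a curve of degree one, or a higher dimensional subvariety of degree at most two.
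\end{remark}

\end{document}
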